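\documentclass[leqno]{article}
\usepackage{amsmath, amssymb}
\newcommand{\ch}{\mathrm{ch}\,}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frl}{\mathfrak l}
\newcommand{\frn}{\mathfrak n}
\newcommand{\frt}{\mathfrak t}
\newcommand{\frv}{\mathfrak v}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\para}[1]{\bigskip\setcounter{equation}{0}\noindent(#1)\ }
\newcommand{\sect}[2]{\bigskip\begin{center}$#1^\circ$ {\bf #2}\end{center}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}
\large
\title{\bf On the characters of tilting modules in the lowest $p^2$-alcove}
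\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Andersen's conjecture on the characters of tilting modules is false for
$\SL_4$ in every characteristic $p\geq5$. It is false in all sufficiently
large characteristics for every simple group of rank at least 3, except
possibly in type $\mathrm B_3$.
\end{abstract}

Let $G$ be a simply connected simple algebraic group over an algebraically
closed field $\Bbbk$ of characteristic $p$, with Coxeter number $h$. For a
dominant weight $\lambda$ let $T(\lambda)$ be the indecomposable tilting
$G$-module of highest weight $\lambda$. Let $T_q(\lambda)$ be its counterpart
for the complex quantum group at a primitive $p$-th root of unity, whose
character is known by Soergel \cite{S97}, \cite{S98}. Andersen \cite{A98}
conjectured that, for $p\geq h$,
\[
\ch T(\lambda)=\ch T_q(\lambda)
\qquad\text{whenever}\quad
\langle\lambda+\rho,\alpha_0^\vee\rangle<p^2 .
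\]
Here $\rho$ is half the sum of the positive roots and $\alpha_0$ is the highest
short root. These $\lambda$ form the lowest $p^2$-alcove.

The conjecture holds for $\SL_2$ by \cite{D93}. Once $p$ exceeds a linear bound
in $h$ it implies Lusztig's conjecture on the irreducible characters, so
Williamson's examples \cite{W} refute it for some groups of large rank. For a
given root system, however, only finitely many primes can be excluded in that
way, as Lusztig's conjecture is true for $p\gg0$ \cite{AJS}. There remained the
problem whether Andersen's conjecture is also true for $p\gg0$; see \cite{RW}
and \cite{LW}. The character formula in terms of the $p$-canonical basis
\cite{RW}, \cite{AMRW} does not answer this by itself, since the number of
alcoves in question grows with $p$. We show that the answer is negative. The
fundamental weights $\varpi_i$ are numbered as in Bourbaki.

\begin{thm}
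(i) Let $G=\SL_n$ with $n\geq4$, and let $p$ be any prime $\geq n$. The weight
\[
\lambda=\Bigl(\frac{p(p+3)}2-2\Bigr)\varpi_2
\]
lies in the lowest $p^2$-alcove, and $\ch T(\lambda)\ne\ch T_q(\lambda)$.
The characters also differ at some weight $\mu$ with
$\langle\mu+\rho,\alpha_0^\vee\rangle<p^2/\lfloor n/2\rfloor+3p$.

(ii) Fix an irreducible root system other than $\mathrm A_1$, $\mathrm A_2$,
$\mathrm B_2$, $\mathrm G_2$, $\mathrm B_3$. For every sufficiently large $p$
there is a dominant $\lambda$ in the lowest $p^2$-alcove with
$\ch T(\lambda)\ne\ch T_q(\lambda)$.
\end{thm}

The first instance of (i) is $T(18\varpi_2)$ for $\SL_4$ in characteristic 5.
By the last assertion of (i), the conjecture cannot be saved by replacing $p^2$
with $cp^2$ for a constant $c>0$ independent of the group, even for $p\gg0$.
We do not decide the types $\mathrm A_2$, $\mathrm B_2$, $\mathrm G_2$,
$\mathrm B_3$, nor whether a constant depending on the root system would do.

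Our point of view resembles that of Kaneda \cite{K}. He untwists the Frobenius on
the multiplicity spaces of a module over a Frobenius kernel, and finds among
them one which prevents the Frobenius direct image of a structure sheaf from
being a tilting bundle. We subject the predicted character to a test of the
same kind, using a subgroup $\SL_2$ which centralizes a nilpotent element. The
untwisted multiplicity spaces attached to $T(\lambda)$ have to be tilting
modules for this subgroup, whereas the quantum character produces a single Weyl
character. The two are incompatible as soon as the highest weight of the latter
reaches $p$. The coroot of our $\SL_2$ is longer than the coroots of $G$, so
this happens well inside the lowest $p^2$-alcove. No result of \cite{K} is
needed.

In $1^\circ$ we turn the test into an inequality for one character value. In
$2^\circ$ we compute that value for quantum tilting modules and prove (i). This
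uses only results of Donkin \cite{D93}, \cite{D98} and of James and Mathas
\cite{JM}. The computation is a variant of Littlewood's evaluation of Schur
functions at roots of unity, whose connection with the quantum Frobenius map is
familiar from Leclerc and Thibon \cite{LT}. In $3^\circ$ we prove (ii). There we
rely on the description of the cohomology of tilting modules by Bezrukavnikov
\cite{B} in the quantum case, and by Achar and Hardesty \cite{AH} in the modular
case. These two papers are the closest earlier work: that irreducible
representations of centralizers are replaced by tilting ones is their result.
What we add is the detection of this difference by characters, and the
location of the weights where it occurs.

\sect{1}{An inequality for modular tilting characters}

\para{1.1}
We refer to \cite[II.E]{J} for tilting modules. Tensor products, duals and
direct summands of tilting modules are tilting. We write $\nabla(\lambda)$ for
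the induced module of highest weight $\lambda$, $(M:\nabla(\lambda))$ for its
multiplicity in a good filtration of $M$, and $M^{[1]}$ for the Frobenius twist
of $M$. Formal characters are regarded as functions on the complex torus with
the same character group. Put
\[
\zeta=\exp(\pi\sqrt{-1}/p),\qquad \eta=\exp(\pi\sqrt{-1}/p^2),
\]
so that $\eta^p=\zeta$. Throughout the paper $p$ is odd.

\para{1.2}
Consider first $\SL_2$, with Weyl characters
$\chi_j(y)=(y^{j+1}-y^{-j-1})/(y-y^{-1})$. By \cite[\S2]{D93}
\begin{align}
\ch T(j)&=\chi_j &&\text{for }0\leq j\leq p-1,\\
\ch T(j)&=\chi_j+\chi_{2p-2-j} &&\text{for }p\leq j\leq2p-2,\\
T(j+pm)&\simeq T(j)\otimes T(m)^{[1]} &&\text{for }p-1\leq j\leq2p-2,\ m\in\bbN.
\end{align}
Thus every tilting $\SL_2$-module has the form
\begin{equation}
M\simeq\bigoplus_{j=0}^{2p-2}T(j)\otimes M_j^{[1]},
\end{equation}
and the untwisted multiplicity spaces $M_j$ are again tilting.

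We have $\chi_j(\zeta)=\sin((j+1)\pi/p)/\sin(\pi/p)$. Hence, by (1)--(3),
$\ch T(j)(\zeta)$ is positive for $j\leq p-2$ and zero for $j\geq p-1$.
Therefore $\ch M(\zeta)\geq0$, and likewise $\ch M_j(\zeta)\geq0$.
Also $\ch T(j)(\eta)>0$ for $j\leq2p-2$, because $2p-1<p^2$. Now (4) gives
\[
\ch M(\eta)=\sum_j\ch T(j)(\eta)\cdot\ch M_j(\zeta)\geq0 .
\]
(These two numbers are the Frobenius--Perron dimensions of $M$ in the categories
$\mathrm{Ver}_p$ and $\mathrm{Ver}_{p^2}$ of \cite{BEO}.) On the other hand,
\begin{equation}
\chi_j(\zeta)<0\qquad\text{for }p\leq j\leq2p-2 .
\end{equation}

\para{1.3}
Let $2\leq r<p$. For an integer $\ell\geq r$ put
$\xi_\ell=\exp(\pi\sqrt{-1}/\ell)$, and let $g_\ell(y)$ be the diagonal matrix
of degree $2r$ with entries
\[
\xi_\ell^{\,r-1-2c}\,y^{\epsilon},\qquad 0\leq c<r,\quad\epsilon=\pm1 .
\]
The outer tensor product of $T(r-1)$ and $T(1)$ defines a homomorphism
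$\SL_2\times\SL_2\to\SL_{2r}=\SL(V)$. The corresponding map of complex tori
sends $(\zeta,\eta)$ to $g_p(\eta)$.

Each indecomposable tilting $\SL(V)$-module is a direct summand of a tensor
product of exterior powers $\wedge^iV$. As $r<p$, the module $\wedge^iV$ is a
direct summand of $V^{\otimes i}$ for $i\leq r$, and
$\wedge^{2r-i}V\simeq(\wedge^iV)^*$. Since $V$ is tilting for
$\SL_2\times\SL_2$, it follows that every tilting $\SL(V)$-module restricts to a
tilting $\SL_2\times\SL_2$-module. The latter is a direct sum of outer tensor
products $T(i)\boxtimes T(j)$, and $\ch T(i)(\zeta)\cdot\ch T(j)(\eta)\geq0$ by
(1.2). This proves

\begin{prop}
Let $2\leq r<p$. For every tilting $\SL_{2r}$-module $M$ the number
$\ch M(g_p(\eta))$ is real and nonnegative.
\end{prop}

\sect{2}{The special linear groups}

\para{2.1}
We regard partitions with at most $n$ parts as dominant weights of $\GL_n$.
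Let $\mu'$ be the conjugate of a partition $\mu$, and $s_\mu$ the Schur
function. For $\ell\geq2$ consider the complex quantum general linear group
whose Hecke parameter is a primitive $\ell$-th root of unity. Let
$T_\ell(\lambda)$, $\nabla_\ell(\lambda)$ and $L_\ell(\lambda)$ be its tilting,
induced and simple modules. For $\ell=p$ the character of $T_\ell(\lambda)$
restricts on $\SL_n$ to that of $T_q(\lambda)$. We need three facts.

First, by \cite[\S4.2]{D98},
\begin{equation}
(T_\ell(\lambda):\nabla_\ell(\mu))=[\nabla_\ell(\mu'):L_\ell(\lambda')],
\end{equation}
the composition multiplicity being taken in any sufficiently large degree. The
same formula holds for $\GL_n$ over $\Bbbk$ \cite[\S3]{D93}. In particular, in
either setting, the left hand side does not depend on $n$ as long as $\lambda$
and $\mu$ have at most $n$ parts.

Second, $L_\ell(\ell\nu)$ is the pull-back of the simple complex module of
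highest weight $\nu$ along the quantum Frobenius map \cite[\S3.2]{D98}. Thus
\begin{equation}
\ch L_\ell(\ell\nu)(z_1,z_2,\dots)=s_\nu(z_1^\ell,z_2^\ell,\dots).
\end{equation}

For the third let $n=2r$ with $r\geq2$, and let $\ell\geq r$. For a partition
$\mu$ with at most $2r$ parts write
\[
\mu_i+2r-i=rm_i+b_i,\qquad m_i\in\bbN,\quad0\leq b_i<r,\quad1\leq i\leq2r,
\]
and define a partition $\mu^{(\ell)}$ by
$\mu^{(\ell)}_i+2r-i=\ell m_i+b_i$. In other words, $\ell-r$ empty runners are
added to the $r$-abacus of $\mu$ with $2r$ beads. The runner removal theorem of
James and Mathas \cite{JM}, stated for tilting modules, reads
\begin{equation}
\ch T_\ell(\lambda^{(\ell)})
=\sum_\mu(T_r(\lambda):\nabla_r(\mu))\,s_{\mu^{(\ell)}} .
\end{equation}
Partitions not of the form $\mu^{(\ell)}$ are absent from (3) by the linkage
principle. The formula reflects the fact that the multiplicities in Soergel's
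character formula depend only on the facets containing the weights.

\para{2.2}
We begin with $\ell=r$. Let $x=(x_1,\dots,x_{2r})$ and $z=(z_1,z_2,\dots)$. By
(2.1.1) and the dual Cauchy identity,
\begin{equation}
\sum_\lambda\ch T_r(\lambda)(x)\,\ch L_r(\lambda')(z)
=\sum_\mu s_\mu(x)s_{\mu'}(z)=\prod_{i,k}(1+x_iz_k),
\end{equation}
where $\lambda$ and $\mu$ have at most $2r$ parts. The numbers
$-\xi_r^{\,r-1-2c}$, $0\leq c<r$, are the $r$-th roots of $-1$, so that
$\prod_c(1+\xi_r^{\,r-1-2c}t)=1+t^r$. At $x=g_r(y)$ the right hand side of (1)
therefore becomes
\begin{align*}
\prod_k(1+y^rz_k^r)(1+y^{-r}z_k^r)
&=\sum_\nu s_\nu(y^r,y^{-r})\,s_{\nu'}(z_1^r,z_2^r,\dots)\\
&=\sum_\nu\chi_{\nu_1-\nu_2}(y^r)\,\ch L_r(r\nu')(z)
\quad\text{by (2.1.2)},
\end{align*}
where $\nu=(\nu_1,\nu_2)$ runs over the partitions with at most two parts. The
conjugate of $r\nu'$ is $(\nu_1^r,\nu_2^r)$, the partition in which each part of
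$\nu$ is repeated $r$ times. As the simple characters are linearly independent,
we get
\begin{equation}
\ch T_r(\lambda)(g_r(y))=\varphi_\lambda(y^r),
\quad\text{where}\quad
\varphi_\lambda=
\begin{cases}
\chi_{\nu_1-\nu_2}&\text{if }\lambda=(\nu_1^r,\nu_2^r),\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\para{2.3}
Now let $\ell\geq r$ be arbitrary. By Weyl's formula
$s_{\mu^{(\ell)}}(g_\ell(y))=\det N/\delta_\ell(y)$, where $\delta_\ell(y)$ is
the Vandermonde determinant of the entries of $g_\ell(y)$, and
\[
N_{(\epsilon,c),i}
=(\xi_\ell^{\,r-1-2c}y^\epsilon)^{\ell m_i+b_i}
=\xi_\ell^{(r-1-2c)b_i}y^{\epsilon b_i}\cdot(-1)^{(r-1)m_i}(y^\ell)^{\epsilon m_i}.
\]
Thus $N=A_\ell(y)\,C_\mu(y^\ell)$, for the square matrices of degree $2r$ given
by
\begin{align*}
A_\ell(y)_{(\epsilon,c),(\epsilon',b)}
&=\delta_{\epsilon,\epsilon'}\,\xi_\ell^{(r-1-2c)b}\,y^{\epsilon b},\\
C_\mu(u)_{(\epsilon,b),i}
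&=\delta_{b,b_i}\,(-1)^{(r-1)m_i}\,u^{\epsilon m_i},
\end{align*}
with $0\leq b<r$. Observe that $A_\ell$ does not depend on $\mu$, and that
$C_\mu$ does not depend on $\ell$.

The numbers $\xi_\ell^{\,r-1-2c}$, $0\leq c<r$, are distinct, so $A_\ell(y)$ is
invertible for all $y\ne0$. For the empty partition each $b$ occurs among the
$b_i$ exactly twice, with $m_i=0$ and $1$, whence
$\det C_\emptyset(u)=\pm(u-u^{-1})^r$. Put
$f_\mu(u)=\det C_\mu(u)/\det C_\emptyset(u)$. As rational functions of $y$ we
then have
\begin{equation}
s_{\mu^{(\ell)}}(g_\ell(y))=f_\mu(y^\ell)\,s_{\emptyset^{(\ell)}}(g_\ell(y)).
\end{equation}
For $\ell=r$ we have $\mu^{(r)}=\mu$ and $s_\emptyset=1$. So (1) and (2.2.2)
give
\[
\sum_\mu(T_r(\lambda):\nabla_r(\mu))\,f_\mu=\varphi_\lambda .
\]
Substituting (1) into (2.1.3), we arrive at

\begin{prop}
Let $\ell\geq r\geq2$, and let $\lambda$ be a partition with at most $2r$ parts.
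Then
\[
\ch T_\ell(\lambda^{(\ell)})(g_\ell(y))
=\varphi_\lambda(y^\ell)\,s_{\emptyset^{(\ell)}}(g_\ell(y)).
\]
\end{prop}

\para{2.4}
Take $\ell=p>r$ and $y=\eta$. We claim that
\begin{equation}
\sigma:=s_{\emptyset^{(p)}}(g_p(\eta))>0 .
\end{equation}
The entries of $g_p(\eta)$ have the arguments $(r-1-2c)\pi/p\pm\pi/p^2$. These
are distinct and lie strictly between $-\pi$ and $\pi$, so
$\delta_p(\eta)\ne0$. Hence, by (2.3),
\[
\sigma=\pm\det A_p(\eta)\,(\zeta-\zeta^{-1})^r/\delta_p(\eta)\ne0 .
\]
The partition $\emptyset^{(p)}=((p-r)^r)$ has its beads at the positions $b$ and
$p+b$, $0\leq b<r$, and so is a $p$-core. By the linkage principle the induced
$\GL_{2r}$-module of this highest weight is simple, and hence tilting. Thus
$\sigma\geq0$ by (1.3), which proves (1).

Let now $p\leq j\leq2p-2$ and $\lambda=(j^r)^{(p)}$. By (2.3) and (1.2.5)
\[
\ch T_q(\lambda)(g_p(\eta))=\chi_j(\zeta)\,\sigma<0 .
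\]
By (1.3), therefore, $\ch T_q(\lambda)$ is not the character of any tilting
$\SL_{2r}$-module. So there is a partition $\mu$ with at most $2r$ parts such
that $s_\mu$ has different coefficients in $\ch T(\lambda)$ and
$\ch T_q(\lambda)$. By (2.1) these coefficients do not change on passing from
$\GL_{2r}$ to $\GL_n$, $n\geq2r$. Finally, if $j=ar$, the beads of $(j^r)$ are at
$b$ and $r(a+1)+b$, $0\leq b<r$, so that $\lambda=((p(a+1)-r)^r)$. We have proved

\begin{thm}
Let $G=\SL_n$, and let $r$ be an integer with $2\leq r\leq n/2$ and $r<p$. Then
$\ch T(\lambda)\ne\ch T_q(\lambda)$ for each of the weights
$\lambda=(j^r)^{(p)}$, $p\leq j\leq2p-2$. In particular this is so for
\[
\lambda=(p(a+1)-r)\varpi_r,\qquad a\in\bbN,\quad p\leq ar\leq2p-2 .
\]
\end{thm}

\para{2.5}
We deduce part (i) of Theorem 1. Let $p\geq n\geq4$, so that $p\geq5$. For the
last weight in Theorem 2
\[
\langle\lambda+\rho,\alpha_0^\vee\rangle=p(a+1)-r+n-1 .
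\]
Take $r=2$ and $a=(p+1)/2$. Then $\lambda=(p(p+3)/2-2)\varpi_2$, and
\[
\langle\lambda+\rho,\alpha_0^\vee\rangle\leq\frac{p^2+5p-6}2
=p^2-\frac{(p-2)(p-3)}2<p^2 .
\]
Next take $r=\lfloor n/2\rfloor$ and $a=\lceil p/r\rceil$. Then
$p\leq ar\leq p+r-1\leq2p-2$. As $a+1<p/r+2$ and $n-1-r<p$, we get
$\langle\lambda+\rho,\alpha_0^\vee\rangle<p^2/r+3p$. This proves (i).

If $n=p-1$, the second choice is $r=(p-1)/2$ and $a=3$. Thus the failure may
occur at a height which is only linear in $p$.

\begin{cor}
Let $p\geq5$ and $G=\SL_{p-1}$. There is a dominant $\lambda$ with
$\langle\lambda+\rho,\alpha_0^\vee\rangle<5p$ and
$\ch T(\lambda)\ne\ch T_q(\lambda)$.
\end{cor}

\sect{3}{The other types}

\para{3.1}
We fix the root system $R$, with Weyl group $W$, and assume from now on that $p$
is sufficiently large. We work both over $\Bbbk$ and over $\bbC$, and use the
same letters in the two settings. Let $\bar G$ be the adjoint group, $T$ a
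maximal torus of it, $\frg$ and $\frt$ their Lie algebras, and
$\cN\subset\frg$ the nilpotent cone. The nilpotent orbits over the two fields
are identified through their Bala--Carter labels.

For a $G$-module $M$ with weights in $\bbZ R$ put
$\cH^\bullet(M)=\rH^\bullet(G_1,M)^{[-1]}$, the cohomology of the Frobenius
kernel with the Frobenius untwisted. For a module over the quantum group take
instead the cohomology of the small quantum group. In either case
$\cH^\bullet(M)$ is a $\bar G$-equivariant coherent sheaf on $\cN$
\cite{AJ}, \cite{GK}. By the long exact sequence, the class
\[
E(M)=[\cH^{\rm even}(M)]-[\cH^{\rm odd}(M)]
\]
in the Grothendieck group of such sheaves is additive in $M$.

Each dominant weight linked to $0$ is uniquely of the form
$w\rho-\rho+p\mu$ with $w\in W$ and $\mu\in\bbZ R$ dominant. For a given $\mu$
let $\lambda_\mu$ be the lowest dominant weight of this form. We use the
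following three theorems.

\medskip
(a) (\cite{AJ}, \cite{KLT}; for the quantum group see \cite{ABG}.)
Let $\lambda=w\rho-\rho+p\mu$ be dominant. Then $\cH^\bullet(\nabla(\lambda))$
is the direct image of the line bundle of weight $\mu$ under the Springer
resolution $\bar G\times^B\frn\to\cN$. It lives in degrees of the parity of the
length of $w$, and the higher direct images vanish.

\medskip
(b) (\cite{B}.)
The sheaf $\cH^\bullet(T_q(\lambda_\mu))$ is supported on the closure of a
single orbit $O_\mu$. Away from the boundary of $O_\mu$ it is an irreducible
equivariant vector bundle on $O_\mu$. Every irreducible $\bar G$-equivariant
vector bundle on every nilpotent orbit arises in this way.

\medskip
(c) (\cite{AH}.)
The sheaf $\cH^\bullet(T(\lambda_\mu))$ is supported on the closure of the same
orbit $O_\mu$. Away from the boundary it is an indecomposable tilting vector
bundle on $O_\mu$. In particular its fiber at a point is a tilting module for
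the identity component of the reductive part of the centralizer of that point.

\medskip
In (b) and (c) the bundle is indecomposable, and so lies in degrees of one
parity.

\para{3.2}
We next construct an invariant which can be compared across the two fields. As
$\cN\cap\frt=\{0\}$, the projection $\pr:\cN\to\frg/\frt$ is finite. The
Grothendieck group of $T$-equivariant coherent sheaves on the vector space
$\frg/\frt$ is the character ring $\bbZ[\bbZ R]$ of $T$. For an equivariant
coherent sheaf $\cF$ on $\cN$ let $\kappa(\cF)\in\bbZ[\bbZ R]$ be the class of
$\pr_*\cF$, and extend $\kappa$ additively.

Let $B$ be any Borel subgroup containing $T$, $\frn$ the Lie algebra of its
unipotent radical, and $\frv\subset\frn$ a $B$-submodule. Let $\cF(\frv,\mu)$ be
the derived direct image of the line bundle of weight $\mu$ under the proper map
$\bar G\times^B\frv\to\cN$. The $T$-fixed points of $\bar G\times^B\frv$ are
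indexed by $W$. At the base point the tangent weights are those roots which are
not weights of $\frn/\frv$, each occurring once, while the weights of
$\frg/\frt$ are all the roots. The localization formula in equivariant
$K$-theory thus gives
\begin{equation}
\kappa(\cF(\frv,\mu))=\sum_{w\in W}w\Bigl(e^\mu\prod_{\alpha}(1-e^{-\alpha})\Bigr),
\end{equation}
with $\alpha$ running over the weights of $\frn/\frv$.

For $\frv=\frn$ this is $m_\mu:=\sum_{w\in W}e^{w\mu}$. By (a), for a tilting
module $M$ in the block of $0$, in either setting,
\[
\kappa E(M)=\sum_{w,\nu}\det(w)\,(M:\nabla(w\rho-\rho+p\nu))\,m_\nu .
\]
Hence
\begin{equation}
\ch T(\lambda_\mu)=\ch T_q(\lambda_\mu)
\quad\Longrightarrow\quad
\kappa E(T(\lambda_\mu))=\kappa E(T_q(\lambda_\mu)).
\end{equation}
As $p$ is large, an inequality $w\rho-\rho+p\nu\leq\lambda_\mu$ forces
$\nu\leq\mu$. By the minimality of $\lambda_\mu$ we also obtain
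\begin{equation}
\kappa E(T_q(\lambda_\mu))\in\pm m_\mu+\sum_{\nu<\mu}\bbZ\, m_\nu ,
\end{equation}
the sum being over dominant $\nu$.

\para{3.3}
Let $L\supset T$ be a Levi subgroup with Lie algebra $\frl$, and let $S$ be the
identity component of its center. Let $e$ be a regular nilpotent element of
$\frl$, and $O$ its $\bar G$-orbit. Put
\[
D=\prod_\gamma(1-e^{-\gamma}),
\]
where $\gamma$ runs over the nonzero weights of $S$ on $\frg/[\frg,e]$, counted
with multiplicities. This is a nonzero element of the character ring of $S$.
As $p$ is large, it is the same over the two fields.

\begin{prop}
There is a positive integer $d$ with the following property. Let $\cF$ be a
$\bar G$-equivariant coherent sheaf supported on the closure of $O$, which away
from the boundary $\partial O$ is a vector bundle on $O$ with fiber $\pi$ at
$e$. Then
\[
\kappa(\cF)|_S=d\,D\cdot\ch\pi|_S .
\]
\end{prop}

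\pf
The $S$-fixed loci of $\frg/\frt$ and $\cN$ are $\frl/\frt$ and the nilpotent
cone $\cN_L$ of $\frl$. They have the same dimension. Let $d$ be the degree of
the finite map $\cN_L\to\frl/\frt$.

At a point $x$ of $O^S=O\cap\frl$ the tangent space is $[\frg,x]^S=[\frl,x]$.
Hence every $L$-orbit in $O^S$ is open. As $Le$ is dense in $\cN_L$, it follows
that $O^S=Le$.

The fibers of $\pr$ over $\frl/\frt$ are finite and $S$-stable, and so consist
of $S$-fixed points. Therefore
$\pr(\partial O)\cap\frl/\frt\subset\pr(\cN_L\setminus Le)$, which is a proper
closed subset of $\frl/\frt$. Let $U$ be the complement of $\pr(\partial O)$ in
$\frg/\frt$. It is open and $S$-stable, and $U^S\ne\emptyset$. The element
$\kappa(\cF)|_S$ is the class of the derived fiber of $\pr_*\cF$ at any
$S$-fixed point, and so may be computed at a general point of $U^S$.

Over $U$ the sheaf $\pr_*\cF$ is the direct image of a vector bundle under the
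finite map of smooth $S$-varieties $O\cap\pr^{-1}U\to U$. The induced map of
fixed loci has degree $d$. Along $Le$ the bundle has $S$-character $\ch\pi|_S$.
The normal weights of the fixed locus are the nonzero weights of $[\frg,e]$ in
the source, and those of $\frg$ in the target. The localization formula now
gives the assertion.
\hfill$\square$

\para{3.4}
Let $L$ be the Levi subgroup whose simple roots are all but $\alpha_i$, with $i$
as in the table below. Then $S$ has rank one, and is a maximal torus of a
reductive part $Z$ of the centralizer of $e$. In each case the identity
component $Z^\circ$ is of type $\mathrm A_1$ \cite[13.1]{C}. Let
$\beta^\vee$ be its coroot. As a cocharacter of $S$ it is, for the right choice
of sign, a positive integral multiple of the fundamental coweight
$\varpi_i^\vee$. Put
\[
\theta=\langle\varpi_i,\alpha_0^\vee\rangle/\langle\varpi_i,\beta^\vee\rangle .
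\]
\[
\begin{array}{|l|c|c|c|}
\hline
\text{type}&i&O&\theta\\ \hline
\mathrm B_n,\ n\geq4&4&(4,4,2n-7)&1/2\\
\mathrm C_n,\ n\geq3&3&(3,3,2n-6)&2/3\\
\mathrm D_n,\ n\geq4&1&(2n-3,1,1,1)&1/2\\
\mathrm F_4&3&\mathrm A_2+\tilde{\mathrm A}_1&\leq3/6\\
\mathrm E_6&4&2\mathrm A_2+\mathrm A_1&\leq3/6\\
\mathrm E_7&4&\mathrm A_3+\mathrm A_2+\mathrm A_1&\leq4/12\\
\mathrm E_8&4&\mathrm A_4+\mathrm A_2+\mathrm A_1&\leq6/30\\ \hline
\end{array}
\]
In the classical types $O$ is given by the sizes of its Jordan blocks. There
$Z^\circ$ is the image of the group $\mathrm{Sp}_2$, $\mathrm{Sp}_2$,
$\mathrm{SO}_3$, respectively, which acts on the multiplicity space of the
repeated block. In the standard coordinates $\beta^\vee$ is
\[
\varepsilon_1+\varepsilon_2+\varepsilon_3+\varepsilon_4,\qquad
\varepsilon_1+\varepsilon_2+\varepsilon_3,\qquad 2\varepsilon_1,
\]
while $\alpha_0^\vee$ is $2\varepsilon_1$, $\varepsilon_1+\varepsilon_2$,
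$\varepsilon_1+\varepsilon_2$. This gives the values of $\theta$. In the
exceptional types the table shows the upper bound
$\langle\varpi_i,\alpha_0^\vee\rangle/\langle\varpi_i,\varpi_i^\vee\rangle$.
Thus always $\theta\leq2/3$.

\para{3.5}
In this paragraph we work over $\bbC$. All implied constants depend only on $R$.
Let $\omega$ be the least positive multiple of $\varpi_i$ which lies in
$\bbZ R$ and satisfies $j:=\langle\omega,\beta^\vee\rangle\geq p$. Then
$j=p+O(1)$, so that
\begin{equation}
p\leq j\leq2p-2,\qquad\langle\omega,\alpha_0^\vee\rangle=\theta p+O(1).
\end{equation}

The sum of the positive coroots of $L$ is a Jacobson--Morozov cocharacter for a
suitable choice of $e$, and we take $Z$ to centralize it. Let
$\frg=\bigoplus_m\frg_m$ be the resulting grading. Let $P$ be the parabolic
subgroup with Lie algebra $\frg_{\geq0}$, and put $\frv=\frg_{\geq2}$. The map
$\bar G\times^P\frv\to\cN$ has the closure of $O$ as its image, and is an
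isomorphism over $O$. Choose a Borel subgroup $B$ with $T\subset B\subset P$
such that $\ind_B^P\omega\ne0$. By the Borel--Weil theorem
$\cF=\cF(\frv,\omega)$ is, away from $\partial O$, the vector bundle on $O$ with
fiber $\ind_B^P\omega$.

The weights of this fiber lie in the convex hull of $W\omega$ and include
$\omega$. As $\omega$ and $\beta^\vee$ are both dominant, the highest weight of
$Z^\circ$ on the fiber is $j$. Hence the fiber has an irreducible
$Z$-constituent $\pi$ whose restriction to $Z^\circ$ contains the irreducible
module of highest weight $j$. By Clifford's theorem
\begin{equation}
(\ch\pi)\circ\beta^\vee\ \text{ is a positive multiple of }\chi_j .
\end{equation}
Let $\mu$ be a weight which gives the pair $(O,\pi)$ in (b).

By (b) and induction on the support we can write
\[
[\cF]=\sum_\nu c_\nu\,E(T_q(\lambda_\nu)),\qquad c_\nu\in\bbZ,
\]
with all the $O_\nu$ in the closure of $O$. Here the terms with $O_\nu=O$ are
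read off from the composition factors of the fiber of $\cF$ at $e$, and so
$c_\mu\ne0$. Choose $\nu\geq\mu$ maximal with $c_\nu\ne0$, and apply $\kappa$.
By (3.2.3), $e^\nu$ occurs in $\kappa(\cF)$. By (3.2.1), $\nu$ is then
$W$-conjugate to $\omega$ minus a sum of distinct roots. With (1) this yields
\[
\langle\mu,\alpha_0^\vee\rangle\leq\langle\nu,\alpha_0^\vee\rangle
\leq\theta p+O(1),
\]
and therefore
\begin{equation}
\langle\lambda_\mu+\rho,\alpha_0^\vee\rangle
\leq p\langle\mu,\alpha_0^\vee\rangle+h-1\leq\theta p^2+O(p).
\end{equation}

\para{3.6}
Suppose that $\ch T(\lambda_\mu)=\ch T_q(\lambda_\mu)$ for the weight $\mu$ of
(3.5). Let $\pi'$ be the fiber of $\cH^\bullet(T(\lambda_\mu))$ at $e$. By (c)
it is a nonzero tilting $Z^\circ$-module. Apply (3.3) over each field, to the
even and the odd parts of $\cH^\bullet$. Together with (3.2.2) this gives
\[
d'\,D\cdot\ch\pi'|_S=\pm\,d\,D\cdot\ch\pi|_S
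\]
with positive integers $d$ and $d'$. The character ring of $S$ is a domain and
$D\ne0$. By (3.5.2), the pull-back of $\pi'$ to $\SL_2$ is thus a nonzero tilting
module whose character is a multiple of $\chi_j$. It has $T(j)$ as a direct
summand. But $p\leq j\leq2p-2$, so by (1.2.2) its character also involves
$\chi_{2p-2-j}$. This is a contradiction. In view of (3.5.3) we have proved

\begin{thm}
Let $R$ be one of the root systems in the table of (3.4). There is a constant
$C$ such that, for every sufficiently large $p$, some dominant weight $\lambda$
linked to $0$ satisfies
\[
\langle\lambda+\rho,\alpha_0^\vee\rangle\leq\theta p^2+Cp
\qquad\text{and}\qquad
\ch T(\lambda)\ne\ch T_q(\lambda).
\]
\end{thm}

As $\theta\leq2/3$, this weight lies in the lowest $p^2$-alcove for large $p$.
The types $\mathrm A_n$, $n\geq3$, were treated in (2.5). This completes the
proof of Theorem 1.

\end{document}
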